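\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Surfaces of general type have polynomially\\[2mm]
many smooth rational curves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract.}
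A minimal complex surface $X$ of general type contains finitely many
smooth rational and elliptic curves, and a packing argument bounds their
number by an exponential function of $K_X^2$. We show that a fixed power
of $K_X^2$ suffices, with no restriction on the Chern numbers. The same
holds for smooth negative curves of any given genus. It follows that the
number of rational points in Mordell's conjecture over a complex function
field is at most polynomial in the number of places of bad reduction.
We also obtain a polynomial bound for integral points on elliptic curves
over such a field.
\end{quote}

\section{Introduction}

S. Lang conjectured that a complex surface $X$ of general type contains
finitely many rational and elliptic curves. F. Bogomolov proved this when
$K_X^2>c_2(X)$, \cite{Bo1}. For smooth curves the assumption on the Chern
numbers is unnecessary.

\begin{theorem}[Lu, Miyaoka, \cite{LM}]
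A minimal surface of general type contains finitely many smooth curves of
genus $0$ or $1$.
\end{theorem}

How many can there be? For lines on a surface in $\PP^3$ the question goes
back to B. Segre, \cite{Se}. Y. Miyaoka gave bounds linear in the Chern
numbers for $(-2)$-curves, \cite{Mi1}, and for rational curves of low
degree under a restriction on $c_2/K_X^2$, \cite{Mi2}. In general the Hodge
index theorem reduces the question to packing a sphere of dimension less
than $b_2(X)$. This gives a bound exponential in $K_X^2$, and we know of no
better one in the literature. We prove that the growth is polynomial.

\begin{theorem}\label{intro-main}
There are an absolute constant $c$ and numbers $\beta(g)$ such that any
minimal surface $X$ of general type contains at most $\beta(g)(K_X^2)^c$
smooth curves of genus $g$ with negative self-intersection.
\end{theorem}

For $g\leq1$ the self-intersection is always negative. We also count the
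singular curves of bounded degree that violate the inequality
$K_X\cdot C\leq A(g-1)$ of algebraic hyperbolicity, for an absolute
constant $A$ (Theorem \ref{main}).

The sections of a fibration are curves to which Theorem \ref{intro-main}
applies. Manin and Grauert proved that a non-isotrivial family of curves of
genus at least $2$ has finitely many sections. L. Caporaso bounded their
number in terms of the genera of the fibre and the base and the number $s$
of singular fibres, \cite{Ca}, and G. Heier made such a bound explicit,
\cite{He}. The uniform Mordell--Lang theorem (\cite{DGH}, \cite{Ku}) gives
a bound exponential in the Mordell--Weil rank, hence exponential in $s$.

\begin{theorem}\label{intro-mordell}
A non-isotrivial relatively minimal fibration of genus $g\geq2$ over a
curve of genus $q$, with $s$ singular fibres, has at most
$\beta'(q)\big(g(s+1)\big)^c$ sections.
\end{theorem}

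For integral points on elliptic curves, the bound of Hindry and Silverman
\cite{HS} is also exponential in the rank. Theorem \ref{elliptic} gives a
bound polynomial in the degree of the discriminant.

Our exponent $c$ is about $2\cdot10^6$. We do not prove Lang's conjecture,
nor the bound independent of $s$ that one expects by analogy with
\cite{CHM}.

The proof runs as follows. By a theorem of Green and Griffiths
\cite{GG}, the curves whose degree is large compared with their genus solve
an algebraic differential equation. Noether's inequality makes its order
$k$ independent of $X$. We project $X$ to the plane and show that the
algebraic solutions of a given degree are covered by a few polynomial maps
from $\C^{k+1}$. The curves we want do not move on $X$, so their projections
are isolated in the strata defined by a discriminant. We then count them by
B\'ezout's theorem in $k+1$ variables. All degrees involved are polynomial in
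$K_X^2$, and the number of variables is fixed.

The plan of finding a differential equation and listing its solutions by
their initial values is familiar from list decoding; see Kopparty
\cite{Ko}. We also recall its use in recent work of Brakensiek, Chen,
Putterman, Zhang and Zheng on Reed--Solomon codes. The matrix in
Proposition \ref{ode} is a form of the extactic matrix of a vector field,
\cite{Pe}, and Lemma \ref{rigid} follows Zariski's discriminant criterion
for equisingularity, \cite{Za}.

\section{Negative curves, jet differentials and rigidity}

Throughout, $X$ is a smooth complex projective surface, $K$ is its
canonical class and $\rho$ is its Picard number. A curve on $X$ is reduced
and irreducible, and $g(C)$ is its geometric genus.

\subsection{Curves on surfaces of general type}

Let $X$ be minimal of general type. We use the following facts from
\cite{BHPV}. The system $|5K|$ has no base points. The curves with
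$K\cdot C=0$ are $(-2)$-curves, and there are fewer than $\rho$ of them.
Noether's formula, Noether's inequality $K^2\geq2p_g-4$ and
$\chi(\OO_X)\geq1$ give
\begin{equation}\label{noether}
c_2\leq 5K^2+36\leq41K^2,\qquad \rho\leq b_2\leq 7K^2+42\leq49K^2.
\end{equation}
For a smooth curve $C\subset X$ of genus $g$, the logarithmic
Miyaoka--Yau inequality \cite{Mi1} states that $(K+C)^2\leq3(c_2+2g-2)$.
By adjunction,
\begin{equation}\label{bmy}
K\cdot C\leq 3c_2-K^2+4(g-1)\leq122K^2+4g.
\end{equation}

The next lemma is well known.

\begin{lemma}\label{countable}
On any surface, only countably many curves satisfy $K\cdot C>2g(C)-2$.
\end{lemma}

\begin{proof}
Otherwise such curves are Zariski dense in a positive-dimensional
subvariety $T$ of the Hilbert scheme. After shrinking $T$, the family has a
simultaneous normalization, so all its members satisfy the inequality.
Replace $T$ by a smooth curve in it. The normalized family $Y\to T$ has a
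dominant map $\varphi:Y\to X$, and $K_Y-\varphi^*K$ is effective.
Restricting to a general fibre gives $2g(C)-2\geq K\cdot C$, a
contradiction.
\end{proof}

For curves of bounded canonical degree, the Hodge index theorem and the
usual moment method for spherical codes are enough.

\begin{lemma}\label{small}
For each $\eta$ there is a number $\gamma(\eta)$ such that any minimal
surface of general type has at most $\gamma(\eta)K^2$ curves with $C^2<0$
and $K\cdot C\leq\eta$.
\end{lemma}

\begin{proof}
By adjunction $-C^2\leq\eta+2$. So it suffices to count distinct curves
$C_1,\dots,C_N$ with fixed values $K\cdot C_i=a$ and $C_i^2=-n$. Put
$\epsilon=a^2/K^2$. By the Hodge index theorem, minus the intersection form
is Euclidean on $K^\perp$. Project the $C_i$ to $K^\perp$ and rescale them
to unit vectors $v_i$. Their scalar products are
\[ u_{ij}=\frac{\epsilon-C_i\cdot C_j}{n+\epsilon}. \]

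Suppose that $K^2$ is large in terms of $\eta$. By \eqref{noether} we then
have $\epsilon\leq1/2$ and $8n\rho\epsilon^2\leq1$. For $i\ne j$, either
$0\leq u_{ij}\leq\epsilon$ or $u_{ij}\leq-1/(3n)$. Since
$\sum u_{ij}^3=\|\sum v_i^{\otimes3}\|^2\geq0$, we get
\[
\sum_{u_{ij}<0}u_{ij}^2\leq3n\sum_{u_{ij}<0}|u_{ij}|^3
\leq3n(N+N^2\epsilon^3).
\]
Hence $\sum u_{ij}^2\leq4n(N+N^2\epsilon^2)$. The matrix $(u_{ij})$ has
trace $N$ and rank at most $\rho$. Cauchy--Schwarz for its eigenvalues gives
\[ N^2\leq\rho\sum u_{ij}^2\leq4n\rho N+N^2/2, \]
so $N\leq8n\rho\leq392nK^2$.

For the remaining values of $K^2$, the dimension of $K^\perp$ is bounded in
terms of $\eta$, and $u_{ij}\leq a^2/(1+a^2)<1$ for $i\ne j$. Then $N$ is
bounded because the sphere is compact.
\end{proof}

\begin{remark}
The exponent in Theorem \ref{intro-main} is at least $1$. Resolve a double
cover of an abelian surface branched along an ample curve with one node.
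The result contains a $(-2)$-curve. It has \'etale covers of every degree
$n$, and these have $n$ times its $K^2$ and at least $n$ such curves.
\end{remark}

\begin{question}
Does Theorem \ref{intro-main} hold with $c=1$?
\end{question}

\subsection{Jet differentials}

Here we repeat the computation of Green and Griffiths (\cite{GG}; see also
\cite{De}), keeping track of its dependence on the surface.

\begin{definition}
A {\it jet differential} of order $k$ and weight $m$ on a complex manifold
is a function on $k$-jets of germs of parametrized curves that is, in local
coordinates $z$, a polynomial in $z',\dots,z^{(k)}$ with holomorphic
coefficients, homogeneous of weight $m$ when $z^{(j)}$ has weight $j$.
Jet differentials form a vector bundle $E_{k,m}$. It has a filtration with
graded pieces
\[
T_l=S^{l_1}\Omega^1\otimes\dots\otimes S^{l_k}\Omega^1,\qquad
l\in\Z_{\geq0}^k,\quad l_1+2l_2+\dots+kl_k=m.
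\]
We write $|l|=\sum l_j$, so that $m/k\leq|l|\leq m$. Let $L$ be a line
bundle on $X$. A curve $C$ is a {\it solution} of
$P\in H^0(X,E_{k,m}\otimes L)$ if $P$ vanishes on every germ that factors
through the normalization of $C$.
\end{definition}

\begin{remark}\label{vanish}
On the normalization $\widetilde C$ the graded pieces are
$K_{\widetilde C}^{|l|}$. Therefore $C$ is a solution of every $P$ as soon as
\[ i\,(2g(C)-2)+L\cdot C<0\qquad\text{for }1\leq i\leq m. \]
\end{remark}

Put $M_l=L+\frac{|l|}2K$. Write $\langle\cdot\rangle$ for the average over
$l$ with weights $\rk T_l=\prod(l_j+1)$. The splitting principle and
Riemann--Roch give
\begin{equation}\label{rr}
\frac{\chi(E_{k,m}\otimes L)}{\rk E_{k,m}}
=\chi(\OO_X)+\frac12\big\langle M_l\cdot(M_l-K)\big\rangle
-\frac{4c_2-K^2}{24}\Big\langle\sum_j l_j(l_j+2)\Big\rangle.
\end{equation}
Fix $k$ and let $m\to\infty$. In the variables $x_j=jl_j/m$, the averages
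are Riemann sums for the probability measure with density proportional to
$x_1\cdots x_k$ on the simplex $\sum x_j=1$. For this measure $x_j$ has mean
$1/k$, and $x_j^2$ has mean $3/(k(2k+1))$. Put
$\lambda_k=1+\frac12+\dots+\frac1k$. Since
$\frac32\sum j^{-2}<\frac52$, for large $m$ we have
\begin{equation}\label{moments}
\langle|l|\rangle=(\lambda_k+o(1))\frac mk,\qquad
\Big\langle\sum_j l_j(l_j+2)\Big\rangle\leq\frac52\Big(\frac mk\Big)^2.
\end{equation}
These estimates do not involve $X$.

\begin{proposition}\label{jets}
Fix $k$ with $\lambda_k\geq13$, for instance $k=250000$. There is an
integer $t\geq2$ such that
$H^0(X,E_{k,4kt}\otimes K^{-t})\ne0$ for every minimal surface $X$ of
general type.
\end{proposition}

\begin{proof}
Take $m=4kt$ and $L=-tK$. Then $M_l=\mu K$ with $\mu=|l|/2-t$. By convexity,
\[
\langle\mu(\mu-1)\rangle\geq\langle\mu\rangle(\langle\mu\rangle-1)
=\big((2\lambda_k-1)^2+o(1)\big)t^2.
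\]
By \eqref{noether}, $4c_2-K^2\leq163K^2$. So \eqref{rr} is at least
\[ K^2t^2\Big(\frac{25^2}2-\frac{163\cdot40}{24}+o(1)\Big). \]
This is positive for a large $t$ chosen independently of $X$.

It remains to show that $H^2$ vanishes. Bogomolov's vanishing theorem
(\cite{Bo2}, see also \cite{De}) states that
$H^0(X,S^aT_X\otimes K^j)=0$ for $a>2j$. Each $T_l$ is a direct sum of
bundles $S^a\Omega^1\otimes K^b$ with $a+2b=|l|\geq4t>2t+2$. Hence
\[
H^2(X,S^a\Omega^1\otimes K^{b-t})^*=H^0(X,S^aT_X\otimes K^{1+t-b})=0.
\]
Thus $H^2(X,E_{k,m}\otimes L)=0$, and $h^0\geq\chi>0$.
\end{proof}

\subsection{Rigid plane curves}\label{plane}

Let $V_e\subset\C[x,y]$ be the space of polynomials of degree at most $e$.
We call $G\in V_e$ {\it monic} if its coefficient of $y^e$ is non-zero. Fix
a monic squarefree polynomial $\Theta$ of degree $b$. For $G\in V_e$ put
\[ \Phi_G(x)=\Res_y\big(G\Theta,\ \partial_y(G\Theta)\big), \]
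where the resultant is taken with formal degrees $e+b$ and $e+b-1$. The
polynomial $\Phi_G$ has degree less than $(e+b)^2$. Its coefficients are
polynomials of degree at most $2(e+b)$ in those of $G$. For monic $G$, we
have $\Phi_G\neq0$ exactly when $G\Theta$ is squarefree.

\begin{definition}
Let $F\in V_e$ be monic with $\Phi_F\ne0$, and let $\Sigma_F\subset\C$ be
the set of roots of $\Phi_F$. The {\it type} of $F$ is the triple
$(e,\deg\Phi_F,\#\Sigma_F)$. We say that $F$ is {\it rigid} with respect to
$\Theta$ if every $G\in V_e$ that is close enough to $F$ and has the same
type is a scalar multiple of $F$.
\end{definition}

Now assume that $K$ is nef, and let $H$ be a base point free divisor on $X$
with $d=H^2>0$. Three general sections of $H$ define a morphism
$\pi:X\to\PP^2$ of degree $d$, with ramification divisor $R\sim K+3H$. The
{\it branch curve} is the union of the one-dimensional components of
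$\pi(R)$. Its degree is at most $H\cdot R$.

Outside the branch curve, $\pi$ is finite and \'etale. Indeed, the finite
part of the Stein factorization is \'etale there by purity. The birational
part is then an isomorphism there, since $X$ has no $(-1)$-curves.

\begin{definition}
A curve $C\subset X$ is {\it $H$-isolated} if only countably many curves
$C'\subset X$ have $g(C')=g(C)$ and $H\cdot C'=H\cdot C$.
\end{definition}

\begin{lemma}\label{rigid}
Let $C$ be $H$-isolated, and suppose that $\pi(C)$ is a curve not contained
in the branch curve. Choose affine coordinates in which the reduced
equations $F$ of $\pi(C)$ and $\Theta$ of the branch curve are monic. Then
$F$ is rigid with respect to $\Theta$.
\end{lemma}

\begin{proof}
Let $e=\deg F$. For $G\in V_e$ near $F$, put
\[ Y_G=\{p\in\pi^{-1}(\C^2):\ G(\pi(p))=0,\ x(p)\notin\Sigma_G\}. \]
For $x\notin\Sigma_G$ the polynomial $G\Theta(x,\cdot)$ has simple roots. So
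$x:Y_G\to\C\setminus\Sigma_G$ is an unramified covering of degree $de$.

Let $\Pi\subset\C$ be a large closed disk with small open disks around the
points of $\Sigma_F$ removed. For $G$ in a small ball around $F$, the set
$\Sigma_G$ misses the compact set $\Pi$. The coverings $Y_G|_\Pi$ form a
continuous family over this ball, so they are all isomorphic. The same is
true of the coverings $\{G=0\}|_\Pi$.

Suppose that $G$ also has the type of $F$. Since $\deg\Phi_G=\deg\Phi_F$,
all roots of $\Phi_G$ lie in the small disks, and each disk contains one.
Since $\#\Sigma_G=\#\Sigma_F$, each disk contains exactly one point of
$\Sigma_G$. Thus $\Pi$ is a deformation retract of $\C\setminus\Sigma_G$, and
its boundary circles are loops around the punctures, including $\infty$.

It follows that $G$ is irreducible. By the Riemann--Hurwitz formula it also
follows that $Y_G$ has a component with the same genus and the same degree
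over the $x$-line as the component $C\cap Y_F$ of $Y_F$. Let $C'\subset X$
be its closure. The centre of the projection $x$ is not on $\pi(C)$ or
$\pi(C')$, so these degrees are $H\cdot C$ and $H\cdot C'$. Hence there are
only countably many possibilities for $C'$, and so for $G$ up to a scalar.

The polynomials of a given type form a constructible subset of $\PP(V_e)$.
This set is countable near $[F]$, so $[F]$ is an isolated point of it.
\end{proof}

\section{Main Results}

We first count rigid solutions of a differential equation in the plane.
Write $y_0=y$. An irreducible monic polynomial $F$ {\it solves}
$Q\in\C[x,y_0,\dots,y_k]$ if the branches $y(x)$ of $F=0$ satisfy
$Q(x,y,y',\dots,y^{(k)})=0$.

\begin{proposition}\label{ode}
Let $\delta\geq1$, and let $Q\ne0$ and $\Theta$ have degree at most $\delta$.
Up to scalars, at most $(2\delta)^{8k+16}$ irreducible polynomials of degree
at most $\delta$ solve $Q$ and are rigid with respect to $\Theta$.
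\end{proposition}

\begin{proof}
Take any finite set of such polynomials, no two of them proportional.

\smallskip
{\it Step 1: sorting.}
Put $Q_0=Q$. If $Q_i\notin\C[x]$, let $y_j$ be the variable of largest index
that occurs in it, and put $Q_{i+1}=\partial Q_i/\partial y_j$. After at
most $\delta$ steps we reach a non-zero element of $\C[x]$, which has no
solutions. So each $F$ solves some $Q_i$ without solving $Q_{i+1}$.

Sort the polynomials by the least such $i$ and by their type. There are at
most $\delta\cdot\delta\cdot(4\delta^2)^2=16\delta^6$ classes. Fix one class
$\mathcal S$, with its indices $i,j$ and its type $(e,n,r)$.

\smallskip
{\it Step 2: parametrization.}
Put $S=Q_{i+1}$, and consider the vector fields
\[
\theta=\partial_x+y_1\partial_{y_0}+\dots+y_j\partial_{y_{j-1}},\qquad
\xi=S\,\theta-\theta(Q_i)\,\partial_{y_j}
\]
on $\C^{j+2}$. The coefficients of $\xi$ have degree at most $\delta$.

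Choose a general $x_0\in\C$. Every $F\in\mathcal S$ has a holomorphic
branch $y_F$ at $x_0$, and its jet
$p_F=(y_F(x_0),\dots,y_F^{(j)}(x_0))\in\C^{j+1}$ satisfies $S(x_0,p_F)\ne0$.
Differentiating $Q_i(x,y_F,\dots,y_F^{(j)})=0$ shows that $\xi$ is tangent to
the curve $x\mapsto(x,y_F,\dots,y_F^{(j)})$ and restricts to $S\,d/dx$ on it.

For $p\in\C^{j+1}$ define a linear map
\[
M(p):V_e\to\C^{e^2+1},\qquad
G\mapsto\big((\xi^\nu G)(x_0,p)\big)_{0\leq\nu\leq e^2}.
\]
Its entries have degree at most $e+e^2\delta\leq2\delta^3$ in $p$. We have
$M(p_F)G=0$ exactly when $G(x,y_F(x))$ vanishes to order greater than $e^2$
at $x_0$. By B\'ezout's theorem this means that $F$ divides $G$. So $M(p_F)$
has kernel $\C F$ and rank $v-1$, where $v=\dim V_e\leq3\delta^2$.

For a general linear map $\Lambda:\C^{e^2+1}\to\C^{v-1}$, the matrices
$\Lambda M(p_F)$ with $F\in\mathcal S$ all have rank $v-1$. Let $G_p\in V_e$
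be the vector of signed maximal minors of $\Lambda M(p)$. Then
$p\mapsto G_p$ is a polynomial map of degree at most $6\delta^5$, and
$G_{p_F}$ is a non-zero multiple of $F$.

\smallskip
{\it Step 3: counting.}
If a polynomial $\Phi$ has degree $n\geq1$ and exactly $r'$ distinct roots,
the Sylvester matrix of $\Phi$ and $\Phi'$ has rank $n+r'-1$. Define a
Zariski closed set $W\subset\C^{j+1}$ by two conditions:
\begin{itemize}
\item[(a)] the coefficient of $x^\nu$ in $\Phi_{G_p}$ vanishes for all $\nu>n$;
\item[(b)] the Sylvester matrix of $\Phi_{G_p}$ and $\Phi_{G_p}'$, with formal
degrees $n$ and $n-1$, has rank at most $n+r-1$.
\end{itemize}
We omit (b) when $n=0$. These conditions are given by equations of degree at
most $8\delta^2\cdot4\delta\cdot6\delta^5\leq(2\delta)^8$. B\'ezout's
inequality \cite{Hz} states that a subset of $\C^N$ defined by equations of
degree at most $T$ has at most $T^N$ irreducible components. So $W$ has at
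most $(2\delta)^{8(k+1)}$ of them.

Each $p_F$ lies in $W$; choose a component $W_F$ through it. Let $p\in W_F$
be close to $p_F$. Then $G_p$ is monic, and $\Phi_{G_p}$ has degree $n$ by
(a). It has at least $r$ distinct roots by continuity, and at most $r$ by
(b). So $G_p$ has the type of $F$, and rigidity gives $G_p\in\C F$. As $W_F$
is irreducible, $G_p\in\C F$ for all $p\in W_F$.

Since $G_{p_F}\neq0$, different $F\in\mathcal S$ give different components.
Summing over the classes, we obtain at most
$16\delta^6(2\delta)^{8k+8}\leq(2\delta)^{8k+16}$ polynomials.
\end{proof}

\begin{proposition}\label{count}
Let $K$ be nef, let $H$ be base point free with $H^2>0$, and let
$P\in H^0(X,E_{k,m}\otimes L)$ be non-zero, where $k,m\geq1$. Suppose that
$H^2$, $H\cdot K$ and $H\cdot L$ are at most $n$. Then $P$ has at most
$(20mn)^{8k+17}$ solutions $C$ that are $H$-isolated and satisfy
$0<H\cdot C\leq n$.
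\end{proposition}

\begin{proof}
Take any finite set of such curves, and let $\pi$, $d$, $R$ be as in
Section \ref{plane}. Choose affine coordinates $x,y$ such that the centre of
the projection $x$ is on neither the branch curve nor any $\pi(C)$. The
equations of all these curves are then monic. We have $H\cdot R\leq4n$.

Where $x,y$ are local coordinates on $X$, write $P$ as a polynomial in the
$x^{(i)}$ and $y^{(i)}$. We claim that its coefficients extend to sections
of $L(2mR)$. The fields $\partial_x,\partial_y$ are holomorphic on $\PP^2$,
so they lift to fields on $X$ with poles bounded by $R$. By induction, a
partial derivative of order $i\geq1$ in $x,y$ of a local holomorphic function
$z$ on $X$ has poles bounded by $(2i-1)R$. By the chain rule, $z^{(i)}$ is a
polynomial in the derivatives of $x$ and $y$ whose coefficients have poles
bounded by $2iR$. Since $P$ has weight $m$, the claim follows.

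On jets with $x'\ne0$, replace the coordinates $y^{(i)}$ by
$y_i=d^iy/dx^i$. Each $y^{(i)}$ is linear in $y_1,\dots,y_i$, with
coefficients polynomial in $x',\dots,x^{(i)}$. So $P$ becomes a non-zero
polynomial in the $x^{(i)}$ and the $y_i$. Let $P_0(y_1,\dots,y_k)$ be a
non-zero coefficient of a monomial in the $x^{(i)}$. It has degree at most
$m$, and its coefficients lie in $H^0(X,L(2mR))$. If a solution $C$ of our
set is not contained in $R$, then $P_0=0$ along $C$. Indeed, near a general
point of $C$ the parametrization $x(\tau)$ is arbitrary.

Let $a$ be a non-zero coefficient of $P_0$, and let $Z$ be its divisor. Take
the norm of $P_0/a$ from $\C(X)[y_1,\dots,y_k]$ to $\C(x,y)[y_1,\dots,y_k]$.
It is non-zero of degree at most $md$. For any constant values of the $y_i$,
the poles of the norm are bounded by $\pi_*Z$. Therefore the same holds for
each of its coefficients. Moreover,
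\[ \deg\pi_*Z=H\cdot(L+2mR)\leq n+8mn. \]
Multiplying by the equation of $\pi_*Z$, we obtain a non-zero
$Q\in\C[x,y,y_1,\dots,y_k]$ of degree at most $\delta=10mn$.

At most $2\delta$ plane curves are components of $\pi_*Z$ or of the branch
curve. Suppose $\pi(C)$ is not one of them. Near a general point of $\pi(C)$,
the norm is a product of $d$ holomorphic factors, one for each sheet of
$\pi$. The factor of a sheet containing a branch of $C$ vanishes along
$\pi(C)$. So the equation of $\pi(C)$ solves $Q$. It has degree at most $n$,
and it is rigid by Lemma \ref{rigid}.

At most $d\leq n$ curves map onto a given plane curve. By Proposition
\ref{ode}, our set has at most
$n\big(2\delta+(2\delta)^{8k+16}\big)\leq(2\delta)^{8k+17}$ elements.
\end{proof}

We now combine this count with the jet differentials of Section 2. Let $k$
and $t$ be as in Proposition \ref{jets}, and put $A=8k$ and $c=8k+17$.
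Part (ii) below is Theorem \ref{intro-main}.

\begin{theorem}\label{main}
There are constants $\beta$ and $\beta(g)$ such that the following holds for
every minimal surface $X$ of general type.
\begin{itemize}
\item[(i)] For each $D\geq0$, at most $\beta\,(K^2+D)^c$ curves satisfy
\[ A\,(g(C)-1)<K\cdot C\leq D. \]
These include all rational and elliptic curves, smooth or not, with
$K\cdot C\leq D$.
\item[(ii)] At most $\beta(g)(K^2)^c$ smooth curves of genus $g$ have negative
self-intersection.
\end{itemize}
\end{theorem}

\begin{proof}
(i) At most $49K^2$ curves have $K\cdot C=0$, and they are rational. Consider
the others. Take $m=4kt$, $L=-tK$, and the non-zero $P$ given by Proposition
\ref{jets}. By Remark \ref{vanish}, each rational curve is a solution. So is
each curve with $g(C)\geq1$ and $K\cdot C>A(g(C)-1)$, because
\[ m(2g(C)-2)+L\cdot C=t\big(A(g(C)-1)-K\cdot C\big)<0. \]
All these curves satisfy $K\cdot C>2g(C)-2$. By Lemma \ref{countable} they
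are $H$-isolated for $H=5K$. Apply Proposition \ref{count} with
$n=25(K^2+D)$.

(ii) By \eqref{bmy}, the curves with $K\cdot C>A(g-1)$ are counted by (i)
with $D=122K^2+4g$. The rest are counted by Lemma \ref{small}.
\end{proof}

The next statement contains Theorem \ref{intro-mordell}.

\begin{theorem}\label{mordell}
Let $f:X\to B$ be a non-isotrivial relatively minimal fibration of genus
$g\geq2$ over a curve of genus $q$, with $s$ singular fibres. Put
$h=K_{X/B}^2$. The number of sections of $f$ is at most
\[ \beta'(q)\,\min\{h+g,\ g(s+1)\}^c, \]
where $\beta'(q)$ depends only on $q$.
\end{theorem}

\begin{proof}
By Arakelov's theorem (see \cite{Be}), $K_{X/B}$ is nef and $h>0$. Suppose
that $q\geq1$. Then $K$ is nef and $K^2=h+8(g-1)(q-1)>0$, so $X$ is minimal
of general type. A section $\sigma$ is a smooth curve of genus $q$, and
$\sigma^2=-K_{X/B}\cdot\sigma\leq0$. Equality would contradict the Hodge
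index theorem. So Theorem \ref{main}(ii) gives the bound in terms of $h+g$.

If $q=0$, pull $f$ back to a double cover of $B$ branched at four points over
which $f$ is smooth. The new fibration is relatively minimal and has an
elliptic base. The number $h$ doubles, and distinct sections stay distinct.
So the previous case applies.

Finally, S.-L. Tan's height inequality \cite{Ta} states that any section
satisfies
\[ K_{X/B}\cdot\sigma\leq(2g-1)(2q-2+3s)-h. \]
If there is a section, this gives $h\leq(2g-1)(2q-2+3s)$, and the second
bound follows from the first.
\end{proof}

Proposition \ref{count} does not need $K$ to be big, and so it applies to
elliptic surfaces too. Let $f:X\to B$ be a relatively minimal elliptic
surface over a curve of genus $q$, with zero section $O$ and fibre $X_b$.
Assume that $w=\chi(\OO_X)>0$. The discriminant has degree $c_2=12w$, every
section has self-intersection $-w$, and
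\[ K\equiv\kappa X_b,\quad \kappa=2q-2+w,\qquad \rho\leq10w+2q. \]
Moreover, $\OO_X(2O)$ is generated by its direct image, which is a sum of
line bundles of degrees $0$ and $-2w$; see \cite{Mr}. The number
$\sigma\cdot O$ is the naive height of a section $\sigma$, and the integral
points are the sections with $\sigma\cdot O=0$.

\begin{theorem}\label{elliptic}
For each integer $a\geq0$, at most $\beta(a,q)\,w^{c(a)}$ sections satisfy
$\sigma\cdot O\leq aw$. The constants depend only on the arguments shown.
\end{theorem}

\begin{proof}
Choose a new $k$ with $\lambda_k\geq6a+40$.

Suppose first that $w\leq2kq+2$. Minus the intersection form is Euclidean on
$X_b^\perp/\mathbb RX_b$, a space of bounded dimension. The classes
$\sigma-O$ have squared length at most $2(a+1)w$, and their squared
distances are at least $2w$. So their number is bounded in terms of $a$
and $q$.

Now let $w\geq2kq+3$, so that $\kappa\geq w/3$. Put $m=kt$ and
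$L=t\big(O-(a+1)wX_b\big)$. Then
\[ M_l\cdot(M_l-K)=-(2a+3)t^2w+(|l|-1)t\kappa,\qquad 4c_2-K^2=48w. \]
By \eqref{moments}, the expression \eqref{rr} is at least
\[ wt^2\Big(\frac{\lambda_k}6-\frac{2a+3}2-5+o(1)\Big). \]
It is positive for a large $t$ depending only on $a$.

On a smooth fibre, $\Omega^1_X$ is an extension of two trivial line bundles.
So the restriction of $T_l^*\otimes K\otimes L^{-1}$ to that fibre is
filtered by line bundles of degree $-t$, and has no sections. By Serre
duality $H^2(X,E_{k,m}\otimes L)=0$. Hence there is a non-zero
$P\in H^0(X,E_{k,m}\otimes L)$. Our sections have $L\cdot\sigma\leq-tw$ and
$m(2q-2)<tw$, so they are solutions of $P$ by Remark \ref{vanish}.

The divisor $H=2O+(2w+2q+1)X_b$ is base point free, and $H^2=4w+8q+4$. Curves
in fibres have $H$-degree at most $2$, while $H\cdot\sigma\geq3$ for
$\sigma\ne O$. So a curve $C'$ with the genus and the $H$-degree of such a
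$\sigma$ dominates $B$, and $K\cdot C'\geq\kappa>2q-2$. By Lemma
\ref{countable}, $\sigma$ is $H$-isolated.

Since $q<w$, the numbers $H^2$, $H\cdot K$, $H\cdot L$ and $H\cdot\sigma$ are
at most $w$ times a constant depending on $a$. Proposition \ref{count} gives
the theorem with $c(a)=8k+17$.
\end{proof}

All three theorems rest on the same dichotomy. If the canonical degree of
a curve is small compared with its genus, the Hodge index theorem counts it.
If the canonical degree is large, the curve cannot move, and it solves a
differential equation whose order does not depend on the surface. That order
then takes the place of the Picard number in the exponent.

\end{document}
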